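\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[Ideals and torsion isotropy]{Ideals in $C^*$-algebras of \'etale groupoids with torsion isotropy}
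\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if the isotropy groups of a locally compact Hausdorff \'etale groupoid are torsion groups, then every nonzero ideal of its reduced $C^*$-algebra contains a nonzero compactly supported function. We assume no amenability, exactness, countability or growth condition. We also prove that a discrete group is a torsion group if and only if, for each of its actions on a $C^*$-algebra, every nonzero ideal of the reduced crossed product meets the algebraic crossed product. In particular, the complex group ring of an amenable torsion group has exactly one $C^*$-norm. This settles, for torsion groups, the question of whether every amenable discrete group is $C^*$-unique.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the ideals of a reduced \'etale groupoid $C^*$-algebra that the unit space does not see. Brix, Carlsen and Sims \cite{BCS} showed that, for an inner-exact groupoid $G$, each ideal of $C^*_r(G)$ is determined by two open invariant sets and by a \emph{purely non-dynamical} ideal of the subquotient between them. This is an ideal that has trivial intersection with the diagonal subalgebra. So the difficulty of the ideal structure lies in the purely non-dynamical ideals.

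Much is known about when such ideals exist. There are none if $G$ is effective \cite{BCFS}. The work on $C^*$-simplicity in \cite{KK,BKKO,Kennedy} has led to criteria for their absence in general groupoids \cite{KKLRU,Boldrini}. When they do exist, they meet the $C^*$-algebra of the interior of the isotropy \cite{BNRSW}. For amenable groupoids whose isotropy has local polynomial growth, Christensen and Neshveyev \cite{CN2} describe them in terms of representations of the isotropy groups. These last two results pass the problem to group $C^*$-algebras, about whose ideals very little is known in general.

It is not even known when an ideal must contain an element that can be written down. The ideal of $C^*(\Z)=C(\TT)$ consisting of the functions that vanish on a semicircle contains no nonzero element of $\C[\Z]$. For locally finite groups nothing like this happens, and Grigorchuk, Musat and R{\o}rdam \cite{GMR} asked whether these are the only groups whose group ring has a unique $C^*$-norm. Alekseev and Kyed \cite{AK} found many amenable groups with more than one norm. On the other hand, uniqueness holds for the lamplighter group, by an observation of Ozawa \cite{Alekseev}, and for some torsion-free metabelian groups \cite{Scarparo}.

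The corresponding problem for $\ell^1(\Gamma)$ is older. A group $\Gamma$ is \emph{$C^*$-unique} if $\ell^1(\Gamma)$ has just one $C^*$-norm, and it is an open question whether every amenable discrete group has this property \cite[Remark~3.6]{LN}. The answer is positive for groups of polynomial growth \cite{BLSV}. Austad and Raum \cite{AR} proved it for locally virtually polycyclic groups, and extended the question to reduced crossed products by arbitrary groups. These results rest on solvability or on growth. Recently Hume \cite{Hume} obtained an algebraic criterion that is valid for all amenable groups, for the ideals that are kernels of quasi-regular representations.

Here we show that elements of infinite order are the only obstruction. Our main result (Corollary~\ref{cor:unique}) is the following uniqueness theorem.
\begin{quote}
\emph{Let $G$ be a locally compact Hausdorff \'etale groupoid whose isotropy groups are torsion groups. Then every nonzero ideal of $C^*_r(G)$ contains a nonzero element of $C_c(G)$.}
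\end{quote}
It is enough that the interior of the isotropy be torsion over a dense set of units. For an arbitrary inner-exact groupoid, we obtain a dynamical ideal that contains every ideal missing $C_c(G)$ (Corollary~\ref{cor:obstruction}). This is an analogue of the obstruction ideal of \cite{AL,BCS}. The torsion hypothesis is exactly what is needed for the conclusion to hold for all actions of $G$ (Theorem~\ref{thm:converse}). We then allow noncommutative coefficients (Theorem~\ref{thm:crossed}).
\begin{quote}
\emph{A discrete group $\Gamma$ is a torsion group if and only if, for every action of $\Gamma$ on a $C^*$-algebra $A$, every nonzero ideal of $A\rtimes_r\Gamma$ contains a nonzero finite sum $\sum_g a_gu_g$.}
\end{quote}
Thus every amenable torsion group is $C^*$-unique, and indeed its group ring already has a unique $C^*$-norm. Moreover, every action of every torsion group has the $\ell^1$-ideal intersection property of \cite{AR}.

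The main idea is simple. If a representation is injective on the group ring, then a F{\o}lner set spans an almost invariant subspace whose linear structure is the same as in the regular representation. We know nothing about the inner product on this subspace. But an element of finite order leaves most of the subspace exactly invariant, and the trace of an operator on an invariant subspace does not depend on the inner product. This produces a state close to the canonical trace.

The other ingredients are more familiar. The passage from almost invariant subspaces to states is standard \cite{Bedos,ALLW}. We remove amenability with a variant of Powers' averaging argument \cite{Powers}, in the form given to it by Haagerup \cite{Haagerup} and Kennedy \cite{Kennedy}. We localise to the interior of the isotropy as in \cite{BNRSW,BCS}, and we use generic continuity of isotropy norms as in \cite{CN1}.

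Our results have two limitations. They show that $C_c(G)$ detects ideals, not that it distinguishes between them, so they do not describe the whole ideal lattice. They also leave open the $C^*$-uniqueness of general amenable groups with elements of infinite order.

\smallskip

We fix notation in Section~\ref{sec:prelim}. In Section~\ref{sec:lemmas} we prove two lemmas and deduce our result for groups. Section~\ref{sec:groupoids} treats groupoids and Section~\ref{sec:crossed} treats crossed products. We finish in Section~\ref{sec:examples} with examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Groupoids and their $C^*$-algebras}
Our groupoids are locally compact, Hausdorff and \'etale, and our conventions are those of \cite{Sims,BCS}. In particular, $G^{(0)}$ is clopen in $G$. We write $\I^\circ(G)$ for the interior of the isotropy. It is an open subgroupoid, and its fibre $\I^\circ(G)_x$ over a unit $x$ is a subgroup of $G^x_x$.

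The reduced norm on $C_c(G)$ is the supremum of the norms in the regular representations on the spaces $\ell^2(G_x)$. On functions supported in an open bisection it equals the supremum norm. The identity map on $C_c(G)$ extends to an injective contraction $j\colon C^*_r(G)\to C_0(G)$. Restriction to $G^{(0)}$ gives a faithful conditional expectation $E\colon C^*_r(G)\to C_0(G^{(0)})$.

Ideals are closed and two-sided. The support $\supp(I)$ of an ideal $I$ is the set of $\gamma\in G$ such that $j(a)(\gamma)\neq0$ for some $a\in I$. For an open invariant set $W\subseteq G^{(0)}$, the \emph{dynamical ideal} $I_W$ is the ideal generated by $C_0(W)$. The sandwiching lemma \cite[Lemma~3.4]{BCS} says in part that if $G$ is inner-exact, then $I\subseteq I_V$, where $V=\supp(I)\cap G^{(0)}$.

We say that a subalgebra of a $C^*$-algebra \emph{detects ideals} if it has nonzero intersection with every nonzero ideal. Equivalently, every representation that is injective on the subalgebra is injective.

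\subsection{Boundaries}
Groups are discrete. We write $n_s$ for the order of a group element $s$, and call a group a \emph{torsion group} if every $n_s$ is finite. A \emph{boundary} of a group $\Lambda$ is a minimal and strongly proximal compact Hausdorff $\Lambda$-space $Z$. This means that the weak$^*$ closure of the orbit of each probability measure on $Z$ contains every point mass. Every group has a boundary whose point stabilisers are all amenable, namely its Furstenberg boundary \cite[Proposition~2.7]{BKKO}.

\section{An averaging lemma and a counting lemma}\label{sec:lemmas}

Our first lemma says that, after averaging, each of finitely many group elements either becomes small or lands in one fixed amenable subgroup.

\begin{lemma}[The averaging lemma]\label{lem:average}
Let $\Lambda$ be a group, let $S\subseteq\Lambda$ be finite and let $0<\eps<1$. There are an amenable subgroup $\Lambda_0\subseteq\Lambda$, elements $g_1,\dots,g_n\in\Lambda$ and a partition $S=S_0\sqcup S_1$ with the following properties.
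\begin{enumerate}
\item We have $g_i^{-1}sg_i\in\Lambda_0$ for all $s\in S_0$ and all $i$.
\item If $(v_g)_{g\in\Lambda}$ are unitaries on a Hilbert space $\bigoplus_{\gamma\in\Lambda}K_\gamma$ such that $v_gK_\gamma=K_{g\gamma}$ for all $g,\gamma$, then
\[
\Big\|\frac1n\sum_{i=1}^n v_{g_i}^*v_sv_{g_i}\Big\|\le 2\sqrt\eps\qquad\text{for all }s\in S_1.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be a boundary of $\Lambda$ with amenable stabilisers. If $s$ does not fix an open set pointwise, then that set has a nonempty open subset that $s$ moves off itself. Treating the elements of $S$ one at a time, we obtain a nonempty open set $U\subseteq Z$ and a partition $S=S_0\sqcup S_1$ such that each $s\in S_0$ fixes $U$ pointwise and each $s\in S_1$ satisfies $sU\cap U=\varnothing$.

Choose $\phi\in C(Z,[0,1])$ that vanishes off $U$ and takes the value $1$. For every probability measure $\mu$ on $Z$ we have $\sup_g\int\phi(gz)\,d\mu(z)=1$. So by the Hahn--Banach theorem, some convex combination of the functions $z\mapsto\phi(gz)$ is everywhere greater than $1-\eps/2$. We may take the weights to be rational. Hence there is a list $g_1,\dots,g_m$, possibly with repetitions, such that each $z\in Z$ satisfies $g_iz\notin U$ for at most $\eps m/2$ indices $i$.

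Fix $z_0\in Z$ and let $\Lambda_0$ be its stabiliser. Delete from the list every $g_i$ with $g_iz_0\notin U$, and call the remaining elements $g_1,\dots,g_n$. Then $n\ge m/2$, so each $z\in Z$ satisfies $g_iz\notin U$ for at most $\eps n$ of them. For $s\in S_0$ we have $sg_iz_0=g_iz_0$, which gives~(1).

For (2), let $P$ be the projection onto the sum of the $K_\gamma$ with $\gamma z_0\in U$, and put $P_i=v_{g_i}^*Pv_{g_i}$. Then $P_i$ is the projection onto the sum of the $K_\gamma$ with $g_i\gamma z_0\in U$, and therefore $\frac1n\sum_i(1-P_i)\le\eps$. Fix $s\in S_1$ and put $b_i=v_{g_i}^*v_sv_{g_i}$. Since $Pv_sP=0$, we have $b_i=(1-P_i)b_i+P_ib_i(1-P_i)$. So for unit vectors $\xi$ and $\eta$, the Cauchy--Schwarz inequality gives
\[
\frac1n\sum_i|(b_i\xi\mid\eta)|\le\frac1n\sum_i\|(1-P_i)\eta\|+\frac1n\sum_i\|(1-P_i)\xi\|\le2\sqrt\eps.\qedhere
\]
\end{proof}

The second lemma is where torsion enters. Given a finite set $F\subseteq\Lambda$ and $s\in\Lambda$, we write
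\[
F_s=\{g\in F:\langle s\rangle g\subseteq F\}.
\]
Suppose that $s_1,\dots,s_l$ have finite order and lie in an amenable subgroup. Applying the F{\o}lner condition to the finite set $\bigcup_k\langle s_k\rangle$, we obtain for each $\eps>0$ a nonempty finite set $F$ such that
\begin{equation}\label{eq:folner}
|F_{s_k}|\ge(1-\eps)|F|\qquad\text{for }k=1,\dots,l.
\end{equation}
The algebra $R$ below is needed only in Section~\ref{sec:crossed}, and the reader may take $R=\C1$ at first.

\begin{lemma}[The counting lemma]\label{lem:count}
Let $s_1,\dots,s_l$ be nontrivial elements of finite order in a group $\Lambda$, let $0<\eps<1$, and let $F\subseteq\Lambda$ be a nonempty finite set satisfying~\eqref{eq:folner}. Let $H$ be a nonzero Hilbert space and let $R\subseteq B(H)$ be a commutative unital algebra. Let $(v_g)_{g\in F}$ be operators on $H$ that are linearly independent over $R$. Suppose that $u_1,\dots,u_l$ are unitaries that commute with $R$ and satisfy
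\[
u_k^{n_{s_k}}=1\qquad\text{and}\qquad u_kv_g\in R^\times v_{s_kg}\quad\text{for all }g\in F_{s_k}.
\]
Then there is a state $\omega$ of $B(H)$ such that $|\omega(u_k)|\le2\eps$ for all $k$.
\end{lemma}

\begin{proof}
There is a finite set $Y\subseteq R^\times$ such that $u_k^pv_g\in Yv_{s_k^pg}$ for all $k$, all $g\in F_{s_k}$ and all $0\le p<n_{s_k}$. Let $W_q$ be the span of the products of at most $q$ elements of $Y$. Since $R$ is commutative, $\dim W_q$ grows at most polynomially. So we can fix $q$ with $\dim W_q\ge(1-\eps)\dim W_{q+1}$. Put
\[
\V=\bigoplus_{g\in F}W_{q+1}v_g\subseteq B(H).
\]
By linear independence the sum is direct, and $\dim\V=|F|\dim W_{q+1}$.

Fix $k$, and let $T_k$ be a set of representatives for the cosets $\langle s_k\rangle g$ that are contained in $F$. For $g\in T_k$ and $0\le p<n_{s_k}$, the space $u_k^pW_qv_g$ has dimension $\dim W_q$ and is contained in $W_{q+1}v_{s_k^pg}$. Hence the sum
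\[
\V_k=\bigoplus_{g\in T_k}\ \bigoplus_{p=0}^{n_{s_k}-1}u_k^pW_qv_g\subseteq\V
\]
is direct, and $\dim\V_k=|F_{s_k}|\dim W_q\ge(1-2\eps)\dim\V$. Left multiplication by $u_k$ permutes the summands of $\V_k$ in cycles of length $n_{s_k}\ge2$. So it preserves $\V_k$ and has trace zero there.

Since $\V$ is finite dimensional, there are $\xi_1,\dots,\xi_m\in H$ such that the map $b\mapsto(b\xi_1,\dots,b\xi_m)$ is injective on $\V$. Let $P$ and $P_k$ be the orthogonal projections of $H^m$ onto the images of $\V$ and $\V_k$. Let $B(H)$ act diagonally on $H^m$, and define $\omega(b)=\Tr(Pb)/\dim\V$. The range of $P_k$ is invariant under $u_k$, so $\Tr(P_ku_k)$ is the trace of the restriction of $u_k$ to that range, which is zero. Therefore
\[
|\Tr(Pu_k)|=|\Tr((P-P_k)u_k)|\le\dim\V-\dim\V_k\le2\eps\dim\V.\qedhere
\]
\end{proof}

We now combine the two lemmas.

\begin{proposition}\label{prop:projective}
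Let $\Lambda$ be a torsion group and let $K=\bigoplus_{\gamma\in\Lambda}K_\gamma$ be a Hilbert space. Let $C\subseteq B(K)$ be a commutative unital $C^*$-algebra with unitary group $\mathcal U(C)$. Let $(v_g)_{g\in\Lambda}$ be unitaries that commute with $C$ and satisfy
\[
v_gK_\gamma=K_{g\gamma}\qquad\text{and}\qquad v_gv_h\in\mathcal U(C)v_{gh}.
\]
Let $\rho$ be a nonzero unital representation of the $C^*$-algebra generated by $C$ and the $v_g$, and suppose that the $\rho(v_g)$ are linearly independent over $\rho(C)$. If $S\subseteq\Lambda\setminus\{e\}$ is finite and $v_s^{n_s}=1$ for all $s\in S$, then
\[
\Big\|\rho\Big(c_e1+\sum_{s\in S}c_sv_s\Big)\Big\|\ge|c_e|\qquad\text{for all scalars }c_e\text{ and }c_s.
\]
\end{proposition}

\begin{proof}
Fix $0<\eps<1$, and take $\Lambda_0$, $g_1,\dots,g_n$, $S_0$ and $S_1$ from Lemma~\ref{lem:average}. The elements $g_i^{-1}sg_i$ with $s\in S_0$ are nontrivial, have finite order and lie in $\Lambda_0$. So there is a set $F$ satisfying~\eqref{eq:folner} for all of them. The unitary $v_{g_i}^*v_sv_{g_i}$ belongs to $\mathcal U(C)v_{g_i^{-1}sg_i}$, and its $n_s$th power is $1$. Lemma~\ref{lem:count} with $R=\rho(C)$ therefore gives a state $\omega$ such that $|\omega(\rho(v_{g_i}^*v_sv_{g_i}))|\le2\eps$ for all $s\in S_0$ and all $i$.

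Define a state by $\omega'(b)=\frac1n\sum_i\omega(\rho(v_{g_i}^*bv_{g_i}))$. Then $|\omega'(b)|\le\|\rho(b)\|$ for all $b$. We have $|\omega'(v_s)|\le2\eps$ for $s\in S_0$, and $|\omega'(v_s)|\le2\sqrt\eps$ for $s\in S_1$ by Lemma~\ref{lem:average}(2). So the norm in the statement is at least $|c_e|-2\sqrt\eps\sum_s|c_s|$. Now let $\eps\to0$.
\end{proof}

\begin{theorem}\label{thm:group}
Let $\Gamma$ be a torsion group and let $\sigma$ be a normalised $\TT$-valued $2$-cocycle on $\Gamma$. Then the twisted group ring $\C[\Gamma,\sigma]$ detects ideals in $C^*_r(\Gamma,\sigma)$.
\end{theorem}

\begin{proof}
Let $\rho$ be a unital representation that is injective on $\C[\Gamma,\sigma]$. Multiply each canonical unitary on $\ell^2(\Gamma)$ by a scalar to obtain a unitary $v_g$ with $v_g^{n_g}=1$. Proposition~\ref{prop:projective} with $C=\C1$ shows that the canonical trace $\tau$ satisfies $|\tau(b)|\le\|\rho(b)\|$ for $b\in\C[\Gamma,\sigma]$, and hence for all $b\in C^*_r(\Gamma,\sigma)$. Since $\tau$ is faithful, $\ker\rho=\{0\}$.
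\end{proof}

\begin{remark}\label{rmk:boundary}
Only the elements of $S_0$ needed to have finite order. So Theorem~\ref{thm:group} holds for every group that has a boundary with amenable stabilisers on which no element of infinite order fixes a nonempty open set pointwise. When the boundary is topologically free, $S_0$ is empty and the argument is the usual proof of $C^*$-simplicity.
\end{remark}

\section{Torsion isotropy and the uniqueness theorem}\label{sec:groupoids}

In a groupoid the isotropy group varies from unit to unit, and amenability of one isotropy group says nothing about its neighbours. What saves us is that Lemmas~\ref{lem:average} and~\ref{lem:count} involve only finitely many relations and finitely many norm estimates. Near a generic unit, all of these persist.

\begin{definition}
Let $G$ be a locally compact Hausdorff \'etale groupoid. We say that $G$ is \emph{torsion at a unit $x$} if $\I^\circ(G)_x$ is a torsion group. We write $G^{(0)}_{\tor}$ for the set of such units, and $O_G$ for the interior of its closure.
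\end{definition}

Conjugation by an open bisection preserves $\I^\circ(G)$, so $G^{(0)}_{\tor}$ is invariant. Since the range and source maps are open, $O_G$ and its closure are invariant too. Every unit at which $G$ is effective in the sense of \cite{BCS} belongs to $G^{(0)}_{\tor}$.

\begin{theorem}\label{thm:main}
Let $G$ be a locally compact Hausdorff \'etale groupoid. Let $\pi\colon C^*_r(G)\to B(H)$ be a representation that is injective on $C_c(\I^\circ(G)|_{O_G})$. Then
\[
|E(a)(x)|\le\|\pi(a)\|\qquad\text{for all }a\in C^*_r(G)\text{ and }x\in\overline{O_G}.
\]
\end{theorem}

\begin{proof}
By continuity it suffices to fix $f\in C_c(G)$, $x_0\in O_G$ and $\delta>0$, and to prove that $|f(x_0)|\le\|\pi(f)\|+2\delta$.

\smallskip
\emph{Step 1: compression to a bundle of groups.}
Write $f=E(f)+\sum_{k=1}^mf_k$, where $f_k\in C_c(B_k)$ for open bisections $B_k\subseteq G\setminus G^{(0)}$. Let $U\subseteq O_G$ be an open neighbourhood of $x_0$ on which $|f-f(x_0)|<\delta$. We shrink $U$, keeping it open and nonempty but not insisting that it contain $x_0$, until one of the following holds for each $k$:
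\begin{enumerate}
\item[(a)] $f_k$ vanishes on $G|_U$;
\item[(b)] $U\subseteq s(B_k)$, the set $B_kU$ consists of isotropy, and there is a scalar $c_k$ such that $|f_k-c_k|<\delta/m$ on $B_kU$.
\end{enumerate}
This is possible for the following reason. If $U$ is not contained in the compact set $s(\supp f_k)$, we remove that set and obtain (a). If $U\subseteq s(B_k)$ and $r(B_ky)\ne y$ for some $y\in U$, we pass to a neighbourhood of $y$ that $B_k$ moves off itself, and again obtain (a). Otherwise we obtain (b) by continuity of $f_k$. Both conditions survive further shrinking.

Let $L$ be the set of $k$ for which (b) holds, and let $\F$ be the free group on generators $(t_k)_{k\in L}$. For $y\in U$, let $w\mapsto w(y)$ be the homomorphism from $\F$ to $\I^\circ(G)_y$ that sends $t_k$ to the element of $B_ky$. Call its image $\Lambda_y$. For each $w$, the map $y\mapsto w(y)$ is a continuous section of $s$, and its image is an open bisection. Since $G^{(0)}$ is clopen,
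\begin{equation}\label{eq:clopen}
\{y\in U:w(y)=w'(y)\}\text{ is clopen in }U\text{ for all }w,w'\in\F.
\end{equation}

For $h\in C_c(U)$ and $w\in\F$, let $h\cdot w\in C_c(\I^\circ(G)|_U)$ be the function that takes the value $h(y)$ at $w(y)$ and vanishes elsewhere. Extend linearly to define $h\cdot d$ for $d\in\C[\F]$. Then $(h\cdot d)*(h'\cdot d')=(hh')\cdot(dd')$ and $(h\cdot d)^*=\bar h\cdot d^*$. Put
\[
b=f(x_0)1+\sum_{k\in L}c_kt_k\in\C[\F].
\]
Estimating on one bisection at a time, we have
\begin{equation}\label{eq:compress}
\|h*f*h-h^2\cdot b\|\le2\delta\qquad\text{for all }h\in C_c(U,[0,1]).
\end{equation}

\smallskip
\emph{Step 2: a generic unit.}
For $d\in\C[\F]$, let $d(y)$ be its image in $\C[\Lambda_y]$, and let $\|d\|_y$ be the norm of $d(y)$ in $C^*_r(\Lambda_y)$. In the regular representation on $\ell^2(G_z)$, the element $h\cdot d$ preserves each subspace $\ell^2(G_z\cap G^y)$. For $y\in U$, the group $\Lambda_y$ acts freely on $G_z\cap G^y$. Hence
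\begin{equation}\label{eq:norm}
\|h\cdot d\|\le\sup_{y\in U}|h(y)|\,\|d\|_y.
\end{equation}

Let $\tau_y$ be the canonical trace of $C^*_r(\Lambda_y)$. Then
\[
\|d\|_y=\sup_{p\ge1}\tau_y\big((d^*d)^p(y)\big)^{1/2p},
\]
and each term is locally constant in $y$ by~\eqref{eq:clopen}. So $y\mapsto\|d\|_y$ is lower semicontinuous, and is therefore continuous at a comeagre set of points. Also, for each $w\in\F$, the set of $y\in U$ for which $w(y)$ has finite order is open by~\eqref{eq:clopen}. It is dense in $U$ because it contains $U\cap G^{(0)}_{\tor}$. Since $\mathbb Q[\F]$ is countable, Baire's theorem gives a point $x\in U$ such that $\Lambda_x$ is a torsion group and $y\mapsto\|d\|_y$ is continuous at $x$ for every $d\in\mathbb Q[\F]$.

\smallskip
\emph{Step 3: transferring finitely many conditions to a neighbourhood.}
Fix $0<\eps<1$. Apply Lemma~\ref{lem:average} to $\Lambda_x$ and $S=\{t_k(x):k\in L\}$ to obtain $\Lambda_0$, $g_1,\dots,g_n$, $S_0$ and $S_1$. The elements of $S$ are nontrivial, because each $B_k$ is disjoint from $G^{(0)}$. For $p=0,1$, put $L_p=\{k\in L:t_k(x)\in S_p\}$. For each $g\in\Lambda_x$ choose $\tilde g\in\F$ with $\tilde g(x)=g$, and put
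\[
w_{ik}=\tilde g_i^{-1}t_k\tilde g_i\qquad\text{and}\qquad s_{ik}=w_{ik}(x).
\]
For $k\in L_0$ the elements $s_{ik}$ lie in $\Lambda_0$. Choose a set $F\subseteq\Lambda_x$ satisfying~\eqref{eq:folner} for all of them.

Lemma~\ref{lem:average}(2), applied to the regular representation of $\Lambda_x$, shows that $\|\frac1n\sum_iw_{ik}\|_x\le2\sqrt\eps$ for $k\in L_1$. By the choice of $x$ and by~\eqref{eq:clopen}, there is an open neighbourhood $U'\subseteq U$ of $x$ such that the following hold for all $y\in U'$:
\begin{enumerate}
\item[(i)] $\|\frac1n\sum_iw_{ik}\|_y\le3\sqrt\eps$ for $k\in L_1$;
\item[(ii)] the elements $\tilde g(y)$, for $g\in F$, are distinct;
\item[(iii)] $w_{ik}(y)^{n_{s_{ik}}}=y$ for $k\in L_0$ and all $i$;
\item[(iv)] $w_{ik}(y)\tilde g(y)=\tilde{g}'(y)$ whenever $k\in L_0$ and $g,g'\in F$ satisfy $s_{ik}g=g'$.
\end{enumerate}

\smallskip
\emph{Step 4: the state.}
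Let $H_0$ be the closed span of $\pi(C_c(U'))H$. It is nonzero, since $\pi$ is injective on $C_c(U')$. By the multiplication rules of Step~1, the formula
\[
v(w)\pi(h)\xi=\pi(h\cdot w)\xi\qquad(h\in C_c(U'),\ \xi\in H)
\]
defines a unitary representation $v$ of $\F$ on $H_0$. We have $v(w)=v(w')$ whenever $w$ and $w'$ agree on $U'$. An approximate identity of $C_0(U')$ converges strongly to the identity on $H_0$. So by~\eqref{eq:norm},
\begin{equation}\label{eq:v}
\|v(d)\|=\sup_{h\in C_c(U',[0,1])}\|\pi(h^2\cdot d)\|\le\sup_{y\in U'}\|d\|_y\qquad\text{for }d\in\C[\F].
\end{equation}

If $v(d)=0$, then $\pi(h\cdot d)=0$ for all $h\in C_c(U')$. Our hypothesis on $\pi$ then gives $h\cdot d=0$, and so $d(y)=0$ for all $y\in U'$. By (ii), the operators $v(\tilde g)$, $g\in F$, are therefore linearly independent. Conditions (iii) and (iv) allow us to apply Lemma~\ref{lem:count} with $R=\C1$. We obtain a state $\omega$ of $B(H_0)$ such that $|\omega(v(w_{ik}))|\le2\eps$ for all $k\in L_0$ and all $i$.

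Put $\omega'(T)=\frac1n\sum_i\omega(v(\tilde g_i)^*Tv(\tilde g_i))$. Then $|\omega'(v(t_k))|\le3\sqrt\eps$ for every $k\in L$; for $k\in L_1$ this follows from (i) and~\eqref{eq:v}. Using~\eqref{eq:v} and~\eqref{eq:compress}, we conclude that
\[
|f(x_0)|-3\sqrt\eps\sum_{k\in L}|c_k|\le|\omega'(v(b))|\le\|v(b)\|\le\|\pi(f)\|+2\delta.
\]
The scalars $c_k$ do not depend on $\eps$, so letting $\eps\to0$ completes the proof.
\end{proof}

\begin{corollary}[The uniqueness theorem]\label{cor:unique}
Let $G$ be a locally compact Hausdorff \'etale groupoid that is torsion at a dense set of units.
\begin{enumerate}
\item Every nonzero ideal of $C^*_r(G)$ contains a nonzero element of $C_c(\I^\circ(G))$.
\item For every ideal $I$ of $C^*_r(G)$, the ideal generated by $I\cap C_c(G)$ is essential in $I$.
\item The algebra $C_c(G)$ has exactly one $C^*$-norm if and only if the full and reduced norms coincide. In particular, it has exactly one $C^*$-norm if $G$ is amenable.
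\end{enumerate}
\end{corollary}

\begin{proof}
Here $O_G=G^{(0)}$. Suppose that $I\cap C_c(\I^\circ(G))=\{0\}$. Theorem~\ref{thm:main}, applied to a representation with kernel $I$, shows that $E(a^*a)=0$ for all $a\in I$. Since $E$ is faithful, $I=\{0\}$. This proves (1), and (2) follows by applying (1) to the ideals contained in $I$.

Every $C^*$-norm on $C_c(G)$ is dominated by the full norm \cite{Sims}. So if the full and reduced norms coincide, then each $C^*$-norm comes from a quotient of $C^*_r(G)$ that is injective on $C_c(G)$, and it equals the reduced norm by (1). The converse is clear.
\end{proof}

\begin{remark}
If $G$ is ample, we may take $U'$ compact and open in Step~3, and then injectivity of $\pi$ is needed in Step~4 only for $h=1_{U'}$. So in Corollary~\ref{cor:unique}(1) the element may be taken to be locally constant. That is, the complex Steinberg algebra of $G$ detects ideals in $C^*_r(G)$.
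\end{remark}

Suppose that $G$ is inner-exact and that all of its isotropy groups are torsion groups. Then Corollary~\ref{cor:unique} applies to each reduction $G|_{V\setminus U}$. So in every triple $(U,V,J)$ of \cite[Theorem~3.7]{BCS} with $U\ne V$, the purely non-dynamical ideal $J$ has an essential ideal generated by compactly supported functions.

Without any hypothesis on the isotropy, we can still say where the ideals that miss $C_c(G)$ are supported.

\begin{corollary}\label{cor:obstruction}
Let $G$ be a locally compact Hausdorff \'etale groupoid and put $W=G^{(0)}\setminus\overline{O_G}$. If $I$ is an ideal of $C^*_r(G)$ such that $I\cap C_c(G)=\{0\}$, then $\supp(I)\subseteq G|_W$. If in addition $G$ is inner-exact, then $I\subseteq I_W$.
\end{corollary}

\begin{proof}
Let $a\in I$ and suppose that $s(\gamma)\in\overline{O_G}$. Theorem~\ref{thm:main} gives
\[
|j(a)(\gamma)|^2\le E(a^*a)(s(\gamma))=0.
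\]
Since $W$ is invariant, this proves the first statement. The second follows from the sandwiching lemma.
\end{proof}

We finish this section with a converse.

\begin{theorem}\label{thm:converse}
Let $G$ be a locally compact Hausdorff \'etale groupoid. The following are equivalent.
\begin{enumerate}
\item Every isotropy group of $G$ is a torsion group.
\item For every continuous action of $G$ on a locally compact Hausdorff space $Y$, the algebra $C_c(G\ltimes Y)$ detects ideals in $C^*_r(G\ltimes Y)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The isotropy groups of $G\ltimes Y$ are isomorphic to subgroups of those of $G$. So (1) implies (2) by Corollary~\ref{cor:unique}.

Conversely, suppose that $\gamma\in G^x_x$ has infinite order. Let $G$ act by left multiplication on the discrete space $Y=G_x/\langle\gamma\rangle$. Then $G\ltimes Y$ is a discrete transitive groupoid with isotropy $\Z$, so
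\[
C^*_r(G\ltimes Y)\cong C\big(\TT,\mathcal K(\ell^2(Y))\big).
\]
Under this isomorphism, the matrix entries of an element of $C_c(G\ltimes Y)$ are Laurent polynomials. So the functions that vanish on a fixed closed semicircle form a nonzero ideal that has trivial intersection with $C_c(G\ltimes Y)$.
\end{proof}

\section{Crossed products with noncommutative coefficients}\label{sec:crossed}

Given an action $\alpha$ of $\Gamma$ on a $C^*$-algebra $A$, we write $A\rtimes_{\alg}\Gamma$ for the algebra of finite sums $\sum_ga_gu_g$. We write $E\colon A\rtimes_r\Gamma\to A$ for the canonical faithful conditional expectation.

We need two known results. The first is Kishimoto's theorem \cite[Theorem~2.1]{Kishimoto}; see also \cite[Theorem~2.13]{KM}. The \emph{Borchers spectrum} of an automorphism $\beta$ of $A$ is $\bigcap_B\Sp(\beta|_B)$, where $B$ ranges over the invariant hereditary subalgebras that generate an essential ideal. The theorem says that if there is no nonzero invariant ideal on which $\beta$ has Borchers spectrum $\{1\}$, then
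\begin{equation}\label{eq:kishimoto}
\inf\{\|xa\beta(x)\|:x\in B_+,\ \|x\|=1\}=0
\end{equation}
for every $a\in A$ and every nonzero hereditary subalgebra $B$.

The second is excision \cite[Proposition~2.2]{AAP}. Let $\varphi$ be a pure state of a $C^*$-algebra, and let $d$ be a positive element with $\|d\|=\varphi(d)=1$. Then there is a net of elements $0\le x_\lambda\le d$ such that $\|x_\lambda bx_\lambda-\varphi(b)x_\lambda^2\|\to0$ for all $b$, and such that $x_\lambda y_\lambda=y_\lambda$ for some nonzero positive elements $y_\lambda$.

The following dichotomy for automorphisms of finite order is a consequence of Kishimoto's theorem, and is surely known to experts.

\begin{lemma}\label{lem:dichotomy}
Let $\beta$ be an automorphism of $A$ with $\beta^n=\mathrm{id}$. Every nonzero ideal $J_0$ of $A$ contains a nonzero ideal $J$ for which one of the following holds.
\begin{enumerate}
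\item[(I)] The ideal $J$ is invariant, and $\beta|_J=\Ad U$ for a unitary $U\in M(J)$ with $U^n=1$.
\item[(O)] For all $a\in A$ and $\eta>0$, every nonzero hereditary subalgebra of $J$ contains a nonzero hereditary subalgebra $B$ such that $\|xa\beta(x)\|\le\eta$ for all positive contractions $x\in B$.
\end{enumerate}
Each of these conditions passes to nonzero ideals contained in $J$.
\end{lemma}

\begin{proof}
The last statement is clear. Put $J_k=J_0\cap\beta(J_0)\cap\dots\cap\beta^k(J_0)$. If $J_{n-1}=\{0\}$, let $J$ be the last nonzero $J_k$. Then $J\cap\beta(J)=\{0\}$, and (O) holds. Otherwise we may replace $J_0$ by $J_{n-1}$, and so assume that $J_0$ is invariant.

Suppose first that $\beta|_{J_0}$ satisfies~\eqref{eq:kishimoto}. If $x_0$ is positive of norm one and $0<\kappa<1$, then $\min\{x_0/(1-\kappa),1\}$ is within $\kappa$ of $x_0$. It also acts as a unit on the nonzero hereditary subalgebra generated by $(x_0-1+\kappa)_+$. Using this once, we may assume that some $e\in J_0$ acts as a unit on the given hereditary subalgebra, and so replace $a$ by $ea\in J_0$. Using it again, for an element $x_0$ supplied by~\eqref{eq:kishimoto}, we obtain (O) with $J=J_0$.

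In the remaining case, $\beta$ has Borchers spectrum $\{1\}$ on some nonzero invariant ideal $J'\subseteq J_0$. The spectrum of $\beta$ on an invariant subalgebra is its finite set of eigenvalues. Choose a nonzero invariant hereditary subalgebra $D\subseteq J'$ for which $\Sp(\beta|_D)$ is minimal under inclusion.

Let $B\subseteq J'$ be an invariant hereditary subalgebra that generates an essential ideal of $J'$. The closed span of $DJ'B$ is nonzero and invariant, so it contains an eigenvector $y\neq0$ of $\beta$. Let $D'\subseteq D$ be the hereditary subalgebra generated by $yy^*$, which is invariant. The map $d\mapsto y^*dy$ from $D'$ to $B$ is injective and commutes with $\beta$. Hence $\Sp(\beta|_B)\supseteq\Sp(\beta|_{D'})=\Sp(\beta|_D)$. As $B$ was arbitrary, $\Sp(\beta|_D)=\{1\}$, so $\beta$ is the identity on $D$.

It follows that $\beta$ restricts to a unitary operator $U$ on the Hilbert $D$-module $\overline{AD}$, and $U^n=1$. Left multiplication identifies the ideal $J$ generated by $D$ with the compact operators on this module. So $U\in M(J)$, and $UbU^*=\beta(b)$ for $b\in J$. This is (I).
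\end{proof}

\begin{theorem}\label{thm:crossed}
Let $\Gamma$ be a discrete group. The following are equivalent.
\begin{enumerate}
\item $\Gamma$ is a torsion group.
\item For every action of $\Gamma$ on a $C^*$-algebra $A$, the algebra $A\rtimes_{\alg}\Gamma$ detects ideals in $A\rtimes_r\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $\gamma\in\Gamma$ has infinite order, then the proof of Theorem~\ref{thm:converse} shows that (2) fails for $A=c_0(\Gamma/\langle\gamma\rangle)$.

Now suppose that $\Gamma$ is a torsion group. Let $\pi\colon A\rtimes_r\Gamma\to B(H)$ be a representation that is injective on $A\rtimes_{\alg}\Gamma$. Fix
\[
a=a_e+\sum_{s\in S}a_su_s,
\]
where $S\subseteq\Gamma\setminus\{e\}$ is finite, $a_e\ge0$ and $\|a_e\|=1$. We will show that $\|\pi(a)\|\ge1$. By scaling and approximation, this gives $\|E(c^*c)\|\le\|\pi(c^*c)\|$ for all $c\in A\rtimes_r\Gamma$, and so $\pi$ is injective.

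Fix $0<\delta<1$, and let $B_0$ be the hereditary subalgebra generated by $(a_e-1+\delta)_+$. Apply Lemma~\ref{lem:dichotomy} to each $\alpha_s$ in turn, starting with the ideal generated by $B_0$. We obtain a nonzero ideal $J$ with $J\cap B_0\ne\{0\}$, and a partition $S=S_{\mathrm I}\sqcup S_{\mathrm O}$, as follows. For $s\in S_{\mathrm I}$, condition (I) holds for $\alpha_s$ with a unitary $U_s$ satisfying $U_s^{n_s}=1$. For $s\in S_{\mathrm O}$, condition (O) holds for $\alpha_s$.

Let $\Lambda$ be the subgroup generated by $S_{\mathrm I}$. It acts on $J$ by inner automorphisms. For each $g\in\Lambda$ choose a unitary $U_g\in M(J)$ that implements $\alpha_g$, taking $U_e=1$ and keeping the $U_s$ already chosen. Put
\[
v_g=U_g^*u_g\in M(J\rtimes_r\Lambda),
\]
and let $C$ be the centre of $M(J)$. Each $v_g$ commutes with $M(J)$. Therefore
\[
v_gv_h=(U_h^*U_g^*U_{gh})v_{gh}\in\mathcal U(C)v_{gh}.
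\]
For $s\in S_{\mathrm I}$, the unitary $U_s$ commutes with $u_s$, so $v_s^{n_s}=1$. In a faithful regular representation of $J\rtimes_r\Lambda$ on a space $\ell^2(\Lambda,K_e)$, the algebra $M(J)$ acts diagonally and the $u_g$ act by translation. So $C$ and the $v_g$ are as in Proposition~\ref{prop:projective}.

By (O), there is a nonzero hereditary subalgebra $B\subseteq J\cap B_0$ such that
\[
\sum_{s\in S_{\mathrm O}}\|xa_s\alpha_s(x)\|\le\delta\qquad\text{for all positive contractions }x\in B.
\]
Choose $d\in B_+$ of norm one and a pure state $\varphi$ of $M(J)$ with $\varphi(d)=1$. Regard the $a_s$ as multipliers of $J$, and put $c_s=\varphi(a_sU_s)$ for $s\in S_{\mathrm I}\cup\{e\}$. Since $da_ed\ge(1-\delta)d^2$, we have $c_e\ge1-\delta$. Excision gives a positive contraction $x\in B$ and a nonzero $y\in B_+$ such that $xy=y$ and
\[
\sum_{s\in S_{\mathrm I}\cup\{e\}}\|xa_sU_sx-c_sx^2\|\le\delta.
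\]
Put $b=c_e1+\sum_{s\in S_{\mathrm I}}c_sv_s$. For $s\in S_{\mathrm I}$ we have $xa_su_sx=xa_sU_sxv_s$. Hence
\begin{equation}\label{eq:xax}
\|xax-x^2b\|\le2\delta.
\end{equation}

Let $H_0=\overline{\pi(y)H}$, which is nonzero. Extend the restriction of $\pi$ to $J\rtimes_r\Lambda$ to the multiplier algebra, on its essential subspace. The elements of $C$ and the $v_g$ commute with $y$, so they leave $H_0$ invariant. We obtain a unital representation $\rho$ on $H_0$ of the $C^*$-algebra that they generate, given by $\rho(c)\pi(y)\xi=\pi(cy)\xi$.

Suppose that a finite sum $\sum_g\rho(z_g)\rho(v_g)$ with $z_g\in C$ is zero. Then $\pi$ annihilates $\sum_g(z_gyU_g^*)u_g\in A\rtimes_{\alg}\Gamma$. So every $z_gy$ is zero, and hence every $\rho(z_g)$ is zero. Thus Proposition~\ref{prop:projective} applies, and $\|\rho(b)\|\ge c_e$. Since $xy=y$, the operator $\pi(x^2b)$ agrees with $\rho(b)$ on $H_0$. By~\eqref{eq:xax},
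\[
\|\pi(a)\|\ge\|\pi(xax)\|\ge\|\rho(b)\|-2\delta\ge1-3\delta.
\]
As $\delta$ was arbitrary, $\|\pi(a)\|\ge1$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Torsion groups}
We record what our results say about the questions in the introduction.

\begin{corollary}
Let $\Gamma$ be a torsion group.
\begin{enumerate}
\item The group ring $\C[\Gamma]$ has a unique $C^*$-norm if and only if $\Gamma$ is amenable. In that case $\Gamma$ is $C^*$-unique.
\item For every action of $\Gamma$ on a $C^*$-algebra $A$, the algebra $\ell^1(\Gamma,A)$ detects ideals in $A\rtimes_r\Gamma$.
\item If a twisted group ring $\C[\Gamma,\sigma]$ is simple, then so is $C^*_r(\Gamma,\sigma)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first statement of (1) follows from Corollary~\ref{cor:unique}(3) and Hulanicki's theorem. The second follows because a $C^*$-norm on $\ell^1(\Gamma)$ is dominated by the $\ell^1$-norm, and so is determined by its restriction to $\C[\Gamma]$. Statement (2) follows from Theorem~\ref{thm:crossed}, and (3) follows from Theorem~\ref{thm:group}.
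\end{proof}

Part (1) applies to the torsion groups of intermediate growth of Grigorchuk \cite{Grigorchuk} and of Nekrashevych \cite{Nekrashevych}, the latter of which are simple. It also applies to everything built from them by taking subgroups, quotients, extensions and directed unions, which includes groups of exponential growth. An infinite finitely generated torsion group is never elementary amenable \cite{Chou}. Parts (2) and (3) apply equally to nonamenable torsion groups, such as free Burnside groups of large odd exponent.

\subsection{Groups with elements of infinite order}
By Theorem~\ref{thm:crossed}, a group that is not a torsion group always has some action for which algebraic detection fails. Its own group ring may nevertheless detect ideals. For instance, Le Boudec \cite{LeBoudec} constructed groups that have trivial amenable radical but are not $C^*$-simple. Among them are groups that act on a regular tree with locally finite vertex stabilisers, and for which the space of ends is a boundary with amenable stabilisers. An element that fixes a nonempty open set of ends fixes a vertex, and so has finite order. By Remark~\ref{rmk:boundary}, every nonzero ideal in the reduced $C^*$-algebra of such a group meets the group ring.

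\subsection{Detection and separation}
Corollary~\ref{cor:unique} does not imply that distinct ideals have distinct intersections with $C_c(G)$, and in general they do not. Suppose that inner-exactness fails at an open invariant set $U$. Then $I_U$ is strictly contained in the kernel of the restriction map $C^*_r(G)\to C^*_r(G|_{G^{(0)}\setminus U})$, but the two ideals contain the same elements of $C_c(G)$. This happens for principal groupoids, such as the coarse groupoid of an expander \cite{HLS}.

We do not know whether every ideal of $C^*(\Gamma)$ is generated by its intersection with $\C[\Gamma]$ when $\Gamma$ is an amenable torsion group. By Corollary~\ref{cor:unique}(2), that intersection always generates an essential ideal of the given one.

\begin{thebibliography}{BNRSW16}

\bibitem[AAP86]{AAP} C.A.~Akemann, J.~Anderson and G.K.~Pedersen, \emph{Excising states of $C^*$-algebras}, Canad. J. Math. \textbf{38} (1986), 1239--1260.

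\bibitem[Al19]{Alekseev} V.~Alekseev, \emph{(Non)-uniqueness of $C^*$-norms on group rings of amenable groups}, in: $C^*$-algebras, Oberwolfach Rep. \textbf{16} (2019).

\bibitem[AK19]{AK} V.~Alekseev and D.~Kyed, \emph{Uniqueness questions for $C^*$-norms on group rings}, Pacific J. Math. \textbf{298} (2019), 257--266.

\bibitem[ALLW18]{ALLW} P.~Ara, K.~Li, F.~Lled\'o and J.~Wu, \emph{Amenability and uniform Roe algebras}, J. Math. Anal. Appl. \textbf{459} (2018), 686--716.

\bibitem[AL18]{AL} P.~Ara and M.~Lolk, \emph{Convex subshifts, separated Bratteli diagrams, and ideal structure of tame separated graph algebras}, Adv. Math. \textbf{328} (2018), 367--435.

\bibitem[AR23]{AR} A.~Austad and S.~Raum, \emph{Detecting ideals in reduced crossed product $C^*$-algebras of topological dynamical systems}, arXiv:2301.01027.

\bibitem[Be95]{Bedos} E.~B\'edos, \emph{Notes on hypertraces and $C^*$-algebras}, J. Operator Theory \textbf{34} (1995), 285--306.

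\bibitem[BLSV78]{BLSV} J.~Boidol, H.~Leptin, J.~Sch\"urmann and D.~Vahle, \emph{R\"aume primitiver Ideale von Gruppenalgebren}, Math. Ann. \textbf{236} (1978), 1--13.

\bibitem[Bo26]{Boldrini} P.~Boldrini, \emph{A characterization of simplicity of reduced groupoid $C^*$-algebras}, arXiv:2609.21553.

\bibitem[BKKO17]{BKKO} E.~Breuillard, M.~Kalantar, M.~Kennedy and N.~Ozawa, \emph{$C^*$-simplicity and the unique trace property for discrete groups}, Publ. Math. IH\'ES \textbf{126} (2017), 35--71.

\bibitem[BCS22]{BCS} K.A.~Brix, T.M.~Carlsen and A.~Sims, \emph{Some results regarding the ideal structure of $C^*$-algebras of \'etale groupoids}, arXiv preprint, 2022.

\bibitem[BCFS14]{BCFS} J.~Brown, L.O.~Clark, C.~Farthing and A.~Sims, \emph{Simplicity of algebras associated to \'etale groupoids}, Semigroup Forum \textbf{88} (2014), 433--452.

\bibitem[BNRSW16]{BNRSW} J.H.~Brown, G.~Nagy, S.~Reznikoff, A.~Sims and D.P.~Williams, \emph{Cartan subalgebras in $C^*$-algebras of Hausdorff \'etale groupoids}, Integral Equations Operator Theory \textbf{85} (2016), 109--126.

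\bibitem[Ch80]{Chou} C.~Chou, \emph{Elementary amenable groups}, Illinois J. Math. \textbf{24} (1980), 396--407.

\bibitem[CN24a]{CN1} J.~Christensen and S.~Neshveyev, \emph{Isotropy fibers of ideals in groupoid $C^*$-algebras}, Adv. Math. \textbf{447} (2024).

\bibitem[CN24b]{CN2} J.~Christensen and S.~Neshveyev, \emph{The ideal structure of $C^*$-algebras of \'etale groupoids with isotropy groups of local polynomial growth}, arXiv:2412.11805.

\bibitem[Gr85]{Grigorchuk} R.I.~Grigorchuk, \emph{Degrees of growth of finitely generated groups, and the theory of invariant means}, Math. USSR-Izv. \textbf{25} (1985), 259--300.

\bibitem[GMR18]{GMR} R.~Grigorchuk, M.~Musat and M.~R{\o}rdam, \emph{Just-infinite $C^*$-algebras}, Comment. Math. Helv. \textbf{93} (2018), 157--201.

\bibitem[Ha16]{Haagerup} U.~Haagerup, \emph{A new look at $C^*$-simplicity and the unique trace property of a group}, in: Operator algebras and applications, Abel Symp. \textbf{12}, Springer, 2016.

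\bibitem[HLS02]{HLS} N.~Higson, V.~Lafforgue and G.~Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{12} (2002), 330--354.

\bibitem[Hu26]{Hume} J.B.~Hume, \emph{Quasi-regular representations, algebraic covers, and singular ideals}, arXiv:2612.01690.

\bibitem[KK17]{KK} M.~Kalantar and M.~Kennedy, \emph{Boundaries of reduced $C^*$-algebras of discrete groups}, J. reine angew. Math. \textbf{727} (2017), 247--267.

\bibitem[Ke20]{Kennedy} M.~Kennedy, \emph{An intrinsic characterization of $C^*$-simplicity}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020), 1105--1119.

\bibitem[KKLRU21]{KKLRU} M.~Kennedy, S.-J.~Kim, X.~Li, S.~Raum and D.~Ursu, \emph{The ideal intersection property for essential groupoid $C^*$-algebras}, arXiv:2107.03980.

\bibitem[Ki82]{Kishimoto} A.~Kishimoto, \emph{Freely acting automorphisms of $C^*$-algebras}, Yokohama Math. J. \textbf{30} (1982), 39--47.

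\bibitem[KM18]{KM} B.K.~Kwa\'sniewski and R.~Meyer, \emph{Aperiodicity, topological freeness and pure outerness: from group actions to Fell bundles}, Studia Math. \textbf{241} (2018), 257--303.

\bibitem[LB17]{LeBoudec} A.~Le Boudec, \emph{$C^*$-simplicity and the amenable radical}, Invent. Math. \textbf{209} (2017), 159--174.

\bibitem[LN04]{LN} C.-W.~Leung and C.-K.~Ng, \emph{Some permanence properties of $C^*$-unique groups}, J. Funct. Anal. \textbf{210} (2004), 376--390.

\bibitem[Ne18]{Nekrashevych} V.~Nekrashevych, \emph{Palindromic subshifts and simple periodic groups of intermediate growth}, Ann. of Math. \textbf{187} (2018), 667--719.

\bibitem[Po75]{Powers} R.T.~Powers, \emph{Simplicity of the $C^*$-algebra associated with the free group on two generators}, Duke Math. J. \textbf{42} (1975), 151--156.

\bibitem[Sc20]{Scarparo} E.~Scarparo, \emph{A torsion-free algebraically $C^*$-unique group}, Rocky Mountain J. Math. \textbf{50} (2020), 1813--1815.

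\bibitem[Si20]{Sims} A.~Sims, \emph{Hausdorff \'etale groupoids and their $C^*$-algebras}, in: Operator algebras and dynamics: groupoids, crossed products, and Rokhlin dimension, Birkh\"auser, 2020.

\end{thebibliography}
\end{document}
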